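\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Unstable disks in fat invariant sets]{Unstable disks in fat invariant sets,\\ with and without domination}
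\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A compact invariant set of a $C^\infty$ diffeomorphism contains a
$k$-dimensional unstable disk as soon as a positive volume set of its points
is non-uniformly expanding along some $k$-planes. No splitting is needed. In
class $C^r$ the same holds when the rate of expansion exceeds $R/r$, where $R$
is the growth rate of the derivative. With a dominated splitting, it suffices
that the derivative have modulus of continuity $o(1/|\log s|)$. Both
thresholds are sharp. This extends a theorem of Alves and Pinheiro and
sharpens one of Ben Ovadia and Burguet.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $f$ is a diffeomorphism of a closed Riemannian manifold $M$ of
dimension $d$. We write $\leb$ for the volume on $M$, $\leb_\gamma$ for the
volume on a submanifold $\gamma$, and $\omega(x)$ for the limit set of the
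forward orbit of $x$. A compact set $\Lambda$ is \emph{invariant} if
$f(\Lambda)\subset\Lambda$. An \emph{unstable disk} is a $C^1$ embedded disk
$\gamma$ of positive dimension such that $\diam f^{-n}(\gamma)$ decays
exponentially. For a subspace $E\subset T_xM$ we put $E_j=Df^j(x)E$, and we
call $f$ \emph{non-uniformly expanding along $E$} if
\begin{equation}\label{nue}\tag{NUE}
\liminf_{n\to\infty}\frac1n\sum_{j=1}^n\log\|Df^{-1}\mid E_j\|<0 .
\end{equation}
A continuous $Df$-invariant splitting $T_\Lambda M=E^{cs}\oplus E^{cu}$ is
\emph{dominated} if, for some $\lambda<1$,
\[
\|Df\mid E^{cs}_x\|\cdot\|Df^{-1}\mid E^{cu}_{f(x)}\|\le\lambda
\quad\text{for all }x\in\Lambda .
\]

Bowen proved that hyperbolic horseshoes have zero volume in class $C^2$
\cite{B1}, but not always in class $C^1$ \cite{B2}. Alves and Pinheiro
\cite[Theorem A]{AP1} generalized the first fact as follows: if $f$ is
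$C^{1+\alpha}$, $\Lambda$ has a dominated splitting, and \eqref{nue} holds
along $E^{cu}$ on a positive volume subset of $\Lambda$, then $\Lambda$
contains an unstable disk. See \cite{AP2,Z} for further developments. Here we
remove first the domination and then the H\"older condition, and we find what
is needed in place of each.

Call $n$ a \emph{$(k,a,A)$-expanding time} for $x$ if there is a
$k$-dimensional subspace $E\subset T_xM$, which may depend on $n$, such that
\begin{equation}\label{e.time}
\|Df^j(x)v\|\le Ae^{-a(n-j)}\|Df^n(x)v\|
\quad\text{for all $v\in E$ and $0\le j\le n$.}
\end{equation}
Let $\chi_k(x)$ be the supremum of the $a>0$ for which, for some $A$, these
times have positive upper density, and let $\chi_k(x)=0$ if there is no such
$a$. By Corollary~\ref{c.compare}, \eqref{nue} along any $k$-dimensional
subspace gives $\chi_k(x)>0$, and $\chi_1(x)$ is the positive part of the
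upper Lyapunov exponent
\[
\overline\chi(x)=\limsup_{n\to\infty}\frac1n\log\|Df^n(x)\|.
\]
For a compact invariant set $\Lambda$ let
\[
R(\Lambda)=\lim_{n\to\infty}\frac1n\log^+\max_{x\in\Lambda}\|Df^n(x)\|,
\]
with the convention $R(\Lambda)/\infty=0$. We call a finite measure
\emph{$k$-smooth} if it is an integral of measures each of which is absolutely
continuous with respect to $\leb_\gamma$ for some $k$-dimensional unstable
disk $\gamma$.

\begin{maintheorem}\label{t.A}
Let $f$ be a $C^r$ diffeomorphism, $1<r\le\infty$. For $\leb$ almost every
$x\in M$ and every $k$ such that
\[
\chi_k(x)>\frac{R(\omega(x))}{r},
\]
the following hold.
\begin{enumerate}
\item The set $\omega(x)$ contains a $k$-dimensional unstable disk.
\item Some accumulation point $\mu$ of $\frac1n\sum_{j<n}\delta_{f^j(x)}$ has
a $k$-smooth restriction to an invariant Borel set of positive $\mu$-measure.
\end{enumerate}
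\end{maintheorem}

As $\omega(x)\subset\Lambda$ for $x\in\Lambda$, the next statement follows at
once. Its first item is the theorem of Alves and Pinheiro with no splitting,
and with no continuity or invariance required of the expanded subspaces.

\begin{maincorollary}\label{c.B}
Let $\Lambda$ be a compact invariant set of a $C^r$ diffeomorphism,
$1<r\le\infty$.
\begin{enumerate}
\item If $r=\infty$ and \eqref{nue} holds along some $k$-dimensional subspace
at each point of a positive volume subset of $\Lambda$, then $\Lambda$
contains a $k$-dimensional unstable disk.
\item If $\Lambda$ is totally disconnected, then
$\overline\chi(x)\le R(\Lambda)/r$ for $\leb$ almost every $x\in\Lambda$.
\end{enumerate}
\end{maincorollary}

The results closest to Theorem~\ref{t.A} concern SRB measures. On surfaces,
Burguet \cite{Bu2} proved that almost every point with
$\overline\chi>R(M)/r$ lies in the basin of an SRB measure; see also
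\cite{BCS}. In any dimension, Ben Ovadia and Burguet \cite[Theorem E]{BB}
obtained an invariant $k$-smooth probability, which they call a generalized
$u$-Gibbs measure, when
\[
\lambda_k(x)>\frac{3k^2}{r-1}\,\widehat R
\]
on a set of positive volume. Here $\widehat R$ is the larger of the values of
$R(M)$ for $f$ and for $f^{-1}$, and $\lambda_k$ is recalled in
\eqref{e.lambda}. The factor $3k^2/(r-1)$ is also present in the
reparametrizations of the recent work \cite{BLT}. We shall see that
$\chi_k\ge\lambda_k$ everywhere. Thus Theorem~\ref{t.A} contains that
existence result, replaces the factor by $1/r$ for all $k$ and $d$, and
applies to almost every individual orbit. Even for $r=\infty$ its hypothesis
is strictly weaker; see Remark~\ref{r.strict}. We do not address the covering
by basins, which \cite{BB,Bu2} also study. For constructions under averaged
forms of domination, see \cite{BaLT,CDP}.

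Now we keep the domination and lower the regularity. Consider the following
condition, in local charts:
\begin{equation}\label{log}\tag{LOG}
\sup_{\dist(x,y)\le s}\|Df(x)-Df(y)\|=o\big(1/|\log s|\big)
\quad\text{as }s\to0 .
\end{equation}
It is strictly weaker than the Dini condition, which provides bounded
distortion in \cite{Bk,DGT}. In particular, the next result contains
\cite[Theorem A]{AP1}.

\begin{maintheorem}\label{t.C}
Let $f$ be a $C^1$ diffeomorphism satisfying \eqref{log}, and let $\Lambda$ be
a compact invariant set with a dominated splitting. For $\leb$ almost every
$x\in\Lambda$ such that \eqref{nue} holds along $E^{cu}_x$, the set
$\omega(x)$ contains an unstable disk of dimension $\dim E^{cu}$.
\end{maintheorem}

Applying this to $f$ or to $f^{-1}$ rules out fat partially hyperbolic
horseshoes.

\begin{maincorollary}\label{c.D}
Let $f$ satisfy \eqref{log}, and let $\Lambda=f(\Lambda)$ be a totally
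disconnected compact set with a dominated splitting in which $E^{cs}$ is
uniformly contracted or $E^{cu}$ is uniformly expanded. Then
$\leb(\Lambda)=0$.
\end{maincorollary}

Neither threshold can be relaxed, already on surfaces.

\begin{maintheorem}\label{t.E}
On the two-dimensional sphere there exist:
\begin{enumerate}
\item for each $1<r<\infty$, a $C^r$ diffeomorphism with a totally
disconnected compact invariant set $\Lambda$ such that
$\overline\chi\ge R(\Lambda)/r>0$ on a positive area subset of $\Lambda$;
\item a $C^1$ diffeomorphism whose derivative has modulus of continuity
$O(1/|\log s|)$ and which has a hyperbolic horseshoe of positive area.
\end{enumerate}
\end{maintheorem}

The mechanisms behind these examples are known. The first is that of Burguet's
examples, see \cite{Bu1} and the introduction of \cite{Bu2}, and the second is
Bowen's \cite{B2}. We only check that they have the stated properties.

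Theorems~\ref{t.A} and~\ref{t.C} follow from versions for the volume on a
disk, which open Sections~\ref{s.disk} and~\ref{s.dom}. The proof of
Theorem~\ref{t.A} starts from Yomdin's subdivision and polynomial approximation
\cite{Y}. Looking for a positive density of times with bounded geometry is the
strategy of \cite{BB,Bu2}, and Lemma~\ref{l.equi} adapts a familiar argument
for standard pairs; compare \cite{D}. The new ingredient is
Proposition~\ref{p.poly}. It replaces the algebraic lemma of Yomdin and Gromov
by a countable partition with bounded distortion and with a \emph{lower} bound
on derivatives, so that charts never have to be counted.

\section{Reparametrizations with a lower bound}\label{s.rep}

In Sections~\ref{s.rep}--\ref{s.disk} we regard $M$ as a submanifold of
$V=\RR^{2d+1}$. Passing to the induced metric changes neither $\chi_k$ nor $R$.
Fix $1\le m\le d$ and $Q=[0,1]^m$. Let $r=q+\alpha$ be finite, with $q\ge1$ an
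integer and $0<\alpha\le1$. For a map $h$ on $Q$, let $\|h\|_r$ be the largest
of the numbers $\sup\|D^ih\|$, $1\le i\le q$, and the $\alpha$-H\"older
constant of $D^qh$. In this section $C$ stands for constants depending only on
$d$ and $r$.

A \emph{tiling} is a countable family of smooth embeddings $\tau:Q\to Q$ such
that the sets $\tau(\inte Q)$ are pairwise disjoint and cover almost all of
$Q$, and
\[
\|D\tau\|\le\tfrac12,\qquad \log|\det D\tau|\ \text{ is $1$-Lipschitz.}
\]

\begin{lemma}\label{l.poly}
Let $h\ne0$ be a real polynomial on $\RR^m$ of degree at most $N=mq$, and let
$s>0$. For all $t\in Q$ outside a set of measure at most $Cs$ we have
$h(t)\neq0$ and
\[
|h(z)-h(t)|\le\tfrac12|h(t)|\quad\text{for all $z\in\CC^m$ with }|z-t|\le s .
\]
\end{lemma}

\begin{proof}
Put $s'=3N\sqrt m\,s$. In one variable $h'/h=\sum_i(t-z_i)^{-1}$, where the
$z_i$ are the complex roots. So $|h'|\le(N/s')|h|$ outside a set of length
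$2Ns'$. By Fubini's theorem, in $m$ variables $|\partial_ih|\le(N/s')|h|$
outside a subset of $Q$ of measure $2Ns'$. Applying this to all the partial
derivatives of $h$, we get, outside a set of measure $Cs$,
\[
|\partial^\beta h(t)|\le(N/s')^{|\beta|}|h(t)|
\quad\text{for every multi-index }\beta .
\]
At such a point $h(t)\ne0$, and Taylor's formula gives
$|h(z)-h(t)|\le(e^{1/3}-1)|h(t)|$ for $|z-t|\le s$.
\end{proof}

The first step of the next proof is a Whitney decomposition relative to complex
zeros, in the spirit of \cite{FY}.

\begin{proposition}\label{p.poly}
Given $\varepsilon>0$, there is $C_\varepsilon=C_\varepsilon(d,r)$ with the
following property. Let $P:\RR^m\to V$ be any polynomial map of degree at most
$q$, and let $G(t)=(t,P(t))$. Then there are a tiling $\Phi$ and numbers
$\rho_\varphi\in(0,1]$, $\varphi\in\Phi$, such that:
\begin{enumerate}
\item $\|G\circ\varphi\|_r\le\varepsilon$;
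\item $|D(G\circ\varphi)(u)v|\ge\rho_\varphi|v|$ for all $u\in Q$ and
$v\in\RR^m$;
\item $\sum_{\rho_\varphi<s}\leb(\varphi(Q))\le C_\varepsilon\sqrt s$ for all
$0<s\le1$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each set $I$ of $m$ coordinates of $\RR^m\times V$, let $F_I$ consist of
these coordinates of $G$, and let $J_I=\det DF_I$. The $J_I$ are polynomials of
degree at most $mq$, and one of them is identically $1$.

\emph{Step 1: regular cubes.} For a closed dyadic cube $S\subset Q$ of side
$\ell$, let $B_S=\{z\in\CC^m:\dist(z,S)<\ell\}$. Call $S$ \emph{regular} if
there is $I$ such that
\begin{equation}\label{e.regular}
|J_{I'}(z')|\le3|J_I(z)|\quad\text{for all $I'$ and all }z,z'\in B_S .
\end{equation}
In that case $J_I$ has no zeros in $B_S$. Apply Lemma~\ref{l.poly} to all the
nonzero $J_I$, with $2(\sqrt m+1)s$ in place of $s$. For $t$ outside a set of
measure $Cs$, every dyadic cube of side at most $2s$ containing $t$ is then
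regular: take $I$ which maximizes $|J_I(t)|$. Hence the maximal regular cubes,
whose interiors are disjoint, cover almost all of $Q$. Those of side less than
$s$ have total volume at most $Cs$, because their parents are not regular.

\emph{Step 2: inverse branches.} Fix a maximal regular cube $S$ of side $\ell$,
and let $F=F_I$ with $I$ as in \eqref{e.regular}. By Cramer's rule, each entry
of $DG\cdot DF^{-1}$ is $0$ or $\pm J_{I'}/J_I$. So there is $C_*=C_*(d)$ with
\[
\|DF^{-1}\|\le\|DG\cdot DF^{-1}\|\le C_*\quad\text{on }B_S .
\]
Let $t\in S$, and let $u\in\CC^m$ satisfy $|u-F(t)|<\ell/C_*$. The solution of
\[
\dot z=DF(z)^{-1}(u-F(t)),\qquad z(0)=t,
\]
stays in $B_S$ up to time $1$, and $F(z(1))=u$. Thus $\psi_t(u)=z(1)$ is a
holomorphic right inverse of $F$ on this ball. It is real at real points, sends
$F(t)$ to $t$, and satisfies $\|D(G\circ\psi_t)\|\le C_*$. Also,
$\det D\psi_t=1/(J_I\circ\psi_t)$ varies in modulus by a factor of at most $3$.
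On the ball of half the radius, Cauchy's estimates give
\begin{equation}\label{e.cauchy}
\|D^i(G\circ\psi_t)\|\le C\ell^{1-i}\quad(1\le i\le q+1),\qquad
\big\|D\log|\det D\psi_t|\big\|\le C/\ell .
\end{equation}

\emph{Step 3: tiles.} Let $0<\eta<1/(2C_*\sqrt m)$. Suppose that
$t\in\inte S$ and that $U\subset\RR^m$ is a closed dyadic cube of side
$\rho\le\eta\dist(t,\partial S)$ with $F(t)\in\inte U$. Then \eqref{e.cauchy}
holds on $U$, and $\psi_t(U)\subset\inte S$. We call $\psi_t(\inte U)$ a
\emph{tile of size $\rho$}.

If two tiles meet, then their images under $F$ are open dyadic cubes which
meet, and so are nested. The two inverse branches agree at a point of the
smaller cube. They then agree on all of it, since $F$ is a local diffeomorphism
on $\inte S$. Hence the tiles are nested. As the sizes are bounded, each tile
lies in a maximal one, and the maximal tiles are disjoint. For almost every
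$t\in S$ the point $F(t)$ is on the boundary of no dyadic cube. Such a $t$ lies
in a maximal tile, of size at least $\frac\eta2\dist(t,\partial S)$.

To each maximal tile $\psi_t(\inte U)$, where $U=u_0+\rho Q$, we attach
\[
\varphi(u)=\psi_t(u_0+\rho u),\qquad\rho_\varphi=\rho .
\]
Let $\Phi$ be the family of these maps, for all $S$. Since
$\rho\le\eta\ell\le\eta$, \eqref{e.cauchy} bounds both $\|G\circ\varphi\|_r$
and the Lipschitz constant of $\log|\det D\varphi|$ by $C\eta$. So, for
$\eta=\eta(\varepsilon,d,r)$ small, $\Phi$ is a tiling and (1) holds. Item (2)
follows from $F(\varphi(u))=u_0+\rho u$.

Finally, the maximal tiles of size less than $s$ in $S$ lie, up to a null set,
within $2s/\eta$ of $\partial S$. If $\ell\ge\sqrt s$, they fill a fraction at
most $C\sqrt s/\eta$ of $S$. By Step 1, the cubes with $\ell<\sqrt s$ have
total volume at most $C\sqrt s$. This gives (3).
\end{proof}

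In the next statement it is essential that $C_1$ does not depend on $g$.

\begin{proposition}\label{p.step}
There is $C_1=C_1(d,r)$ such that, for every $C^r$ diffeomorphism $g$ of $M$,
there is $\delta\in(0,1]$ with the following property. Let $\sigma:Q\to M$
satisfy $\|\sigma\|_r\le\delta$, and put
$L(\sigma)=1+\min_{\sigma(Q)}\|Dg\|$. Then there are a tiling $\cT(\sigma)$ and
numbers $\xi_\tau\ge0$, $\tau\in\cT(\sigma)$, such that, writing
$\sigma'=g\circ\sigma\circ\tau$:
\begin{enumerate}
\item $\|\sigma'\|_r\le\delta$;
\item $|v|\le e^{\xi_\tau}L(\sigma)^{1/r}
\big(|D\tau(u)v|+\delta^{-1}|D\sigma'(u)v|\big)$ for all $u\in Q$ and
$v\in\RR^m$;
\item $\sum_\tau\xi_\tau^2\leb(\tau(Q))\le C_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Extend $g$ to a compactly supported $C^r$ map of $V$ which, near $M$, is the
nearest point projection followed by $g$. This leaves $\|Dg\|$ unchanged on
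$M$. In the chain rule for $D^i(g\circ\sigma)$, every term other than
$Dg(\sigma)D^i\sigma$ contains at least two derivatives of $\sigma$ as factors.
Moreover, the $\alpha$-H\"older constant and the oscillation of $Dg\circ\sigma$
are $O(\delta^\alpha)$. So, for a constant $C_g$ depending on $g$, and for
$\delta$ small,
\[
\|g\circ\sigma\|_r\le\delta\min_{\sigma(Q)}\|Dg\|+C_g\delta^{1+\alpha}
\le\delta L(\sigma).
\]

Let $N=\lceil L(\sigma)^{1/r}\rceil\le2L(\sigma)^{1/r}$, and cut $Q$ into $N^m$
cubes, parametrized by maps $\theta(u)=u_0+u/N$. Fix $\theta$, and let
$h=\delta^{-1}g\circ\sigma\circ\theta$. The $\alpha$-H\"older constant of $D^qh$
is at most $L(\sigma)N^{-r}\le1$. So the Taylor polynomial $P$ of $h$ of degree
$q$ at $0$ satisfies $\|h-P\|_r\le C_0=C_0(d,r)$. Let $\Phi$ be given by
Proposition~\ref{p.poly} for $P$. For $\varphi\in\Phi$ the chain rule gives
\[
\|h\circ\varphi\|_r\le\|P\circ\varphi\|_r+\|(h-P)\circ\varphi\|_r
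\le C\varepsilon\le1,
\]
once $\varepsilon=\varepsilon(d,r)$ is fixed small enough. The maps
$\tau=\theta\circ\varphi$, for all $\theta$ and $\varphi$, form a tiling, and
(1) holds because $\sigma'=\delta\,h\circ\varphi$. Next,
\begin{align*}
\rho_\varphi|v|&\le|D\varphi\,v|+|D(P\circ\varphi)v|
\le(1+C_0)|D\varphi\,v|+|D(h\circ\varphi)v|\\
&=(1+C_0)N|D\tau\,v|+\delta^{-1}|D\sigma'v| .
\end{align*}
This gives (2) with $e^{\xi_\tau}=2(1+C_0)/\rho_\varphi$. By
Proposition~\ref{p.poly}(3), the sets $\tau(Q)$ with $\xi_\tau>s$ have total
volume at most $Ce^{-s/2}$, which implies (3).
\end{proof}

\section{Expanding times and distortion control}\label{s.times}

We first relate $\chi_k$ to the usual notions of expansion, by means of the
lemma of Pliss \cite{Pl}; see also \cite[Lemma 3.1]{ABV}.

\begin{lemma}[Pliss]\label{l.pliss}
Given $c_3\ge c_2>c_1>0$, there is $\theta>0$ such that, if
$a_1,\dots,a_N\le c_3$ and $a_1+\dots+a_N\ge c_2N$, then at least $\theta N$
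integers $n\in[1,N]$ satisfy $a_{j+1}+\dots+a_n\ge c_1(n-j)$ for all
$0\le j<n$.
\end{lemma}

The exponent used in \cite{BB} is
\begin{equation}\label{e.lambda}
\lambda_k(x)=\sup_{p\ge1}\limsup_{n\to\infty}\frac1n\Big(\log\|\wedge^kDf^n(x)\|
-\frac1p\sum_{j<n}\log\max_{0\le i<k}\|\wedge^iDf^p(f^j(x))\|\Big),
\end{equation}
where $\|\wedge^0Df^p\|=1$. In particular $\lambda_1=\overline\chi$.

\begin{corollary}\label{c.compare}
For every $x$ we have $\chi_k(x)\ge\lambda_k(x)$ and
$\chi_1(x)=\max\{\overline\chi(x),0\}$. If the lower limit in \eqref{nue}
equals $-c<0$ for a $k$-dimensional subspace, then $\chi_k(x)\ge c$.
\end{corollary}

\begin{proof}
Write $\mathfrak m(T)=\|T^{-1}\|^{-1}$. Let $p\ge1$ and $a>0$, and suppose that
for arbitrarily large $n$ there is a $k$-dimensional $E\subset T_xM$ with
\begin{equation}\label{e.crit}
\sum_{j<n}\log\mathfrak m(Df^p\mid E_j)\ge apn .
\end{equation}
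We claim that $\chi_k(x)\ge a$. For some $0\le i<p$, the $n/p+O(1)$ terms with
$j\equiv i\pmod p$ add up to at least $an$. Given $0<a'<a$,
Lemma~\ref{l.pliss} provides a number proportional to $n$ of integers
$l\le n/p+1$ such that $\|Df^{-pj}\mid E_{i+pl}\|\le e^{-a'pj}$ for
$0\le j\le l$. Each such $i+pl$ is a $(k,a',A)$-expanding time, with $A$
depending only on $f$, $p$ and $a'$. This proves the claim.

The case $p=1$ gives the last assertion. For the first, choose $E$ such that
$|\det(Df^n\mid E)|=\|\wedge^kDf^n(x)\|$. Then
\begin{gather*}
\mathfrak m(Df^p\mid E_j)\ge
|\det(Df^p\mid E_j)|\,\big/\,\|\wedge^{k-1}Df^p(f^j(x))\|,\\
\sum_{j<n}\log|\det(Df^p\mid E_j)|=p\log\|\wedge^kDf^n(x)\|+O(p^2).
\end{gather*}
So \eqref{e.crit} holds for some $p$ and infinitely many $n$ whenever
$0<a<\lambda_k(x)$. Finally, \eqref{e.time} with $j=0$ shows that
$\chi_1\le\max\{\overline\chi,0\}$.
\end{proof}

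\begin{remark}\label{r.strict}
One may have $\lambda_k<0<\chi_k$ on a set of positive volume. Let $T$ be a
linear Anosov map of $\mathbb T^2$ with exponents $\pm h$. Let $f_1$ be a
$C^\infty$ surface diffeomorphism with a figure-eight attractor whose saddle
has unstable exponent $h'>2h$. In its basin the empirical measures converge to
the Dirac mass at the saddle, so $\overline\chi\le0$ almost everywhere there,
by \cite{Bu2} or Theorem~\ref{t.A}. For $f_1\times T\times T$ we then have
$\lambda_2\le2h-h'<0$ and $\chi_2\ge h$ at almost every point over this basin.
\end{remark}

Now we iterate Proposition~\ref{p.step}. Fix $g$, the corresponding $\delta$,
and an embedding $\sigma_0:Q\to M$ with $\|\sigma_0\|_r\le\delta$. For almost
every $t\in Q$ we may set $u_0=t$ and define inductively $\tau_n$ as the element
of $\cT(\sigma_{n-1})$ with $u_{n-1}\in\tau_n(\inte Q)$, together with
\[
u_n=\tau_n^{-1}(u_{n-1}),\qquad\sigma_n=g\circ\sigma_{n-1}\circ\tau_n,\qquad
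\xi_n=\xi_{\tau_n}.
\]
With $\Psi_n=\tau_1\circ\dots\circ\tau_n$ we have
$\sigma_n=g^n\circ\sigma_0\circ\Psi_n$ and $\sigma_n(u_n)=g^n(\sigma_0(t))$.

We view all these objects as random variables on $(Q,\leb)$. The sets
$\Psi_n(\inte Q)$ form a countable partition $\cP_n$ modulo null sets, which
refines $\cP_{n-1}$. Conditioned on an element of $\cP_n$, the point $u_n$ has
density
\[
w_n=|\det D\Psi_n|\,/\,\leb(\Psi_n(Q)).
\]

\begin{lemma}[Bounded distortion]\label{l.dist}
The function $\log w_n$ is $2$-Lipschitz, and $g^{-j}\circ\sigma_n$ is
$\delta2^{-j}$-Lipschitz for $0\le j\le n$.
\end{lemma}

\begin{proof}
The function $\log|\det D\Psi_n|$ is the sum over $1\le j\le n$ of
$\log|\det D\tau_j|\circ\tau_{j+1}\circ\dots\circ\tau_n$, which is
$2^{j-n}$-Lipschitz. For the second claim, use
$g^{-j}\circ\sigma_n=\sigma_{n-j}\circ\tau_{n-j+1}\circ\dots\circ\tau_n$.
\end{proof}

\begin{lemma}\label{l.loss}
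There is $C_2=C_2(d,r)$ such that, for almost every $t$ and every $T>0$, all
integers $n$ outside a set of upper density at most $C_2/T$ satisfy
\begin{equation}\label{e.loss}
\xi_{j+1}+\dots+\xi_n\le T(n-j)\quad\text{for all }0\le j<n .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{l.dist}, $w_{n-1}\le e^{2\sqrt d}$. So
Proposition~\ref{p.step}(3) gives
\[
\EE(\xi_n^2\mid\cP_{n-1})\le e^{2\sqrt d}C_1=:C_2^2 .
\]
The martingale differences $\xi_n-\EE(\xi_n\mid\cP_{n-1})$ are bounded in
$L^2$, and so obey the strong law of large numbers. Hence
$\limsup\frac1N\sum_{n\le N}\xi_n\le C_2$ almost everywhere.

Take the largest $n\le N$ violating \eqref{e.loss} and a corresponding interval
$(j,n]$, and repeat with $j$ in place of $N$. This covers all the violating
$n\le N$ by disjoint intervals on which the mean of $\xi$ exceeds $T$. As
$\xi\ge0$, their total length is at most $T^{-1}\sum_{n\le N}\xi_n$.
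\end{proof}

Let $\cX$ be the set of pairs $(\sigma,w)$, where $\sigma:Q\to M$ satisfies
$\|\sigma\|_r\le\delta$, and $w$ is a probability density on $Q$ whose
logarithm is $2$-Lipschitz. Since $r>1$, this is a compact metric space for the
$C^1\times C^0$ distance.

\begin{lemma}\label{l.equi}
For almost every $t$ and every continuous $\Theta:\cX\times Q\to\RR$, the
Ces\`aro averages of
\[
Y_n=\Theta(\sigma_n,w_n,u_n)-\int_Q\Theta(\sigma_n,w_n,u)\,w_n(u)\,du
\]
tend to zero.
\end{lemma}

\begin{proof}
It is enough to treat a countable dense set of $\Theta$, so we fix one and
assume it Lipschitz. The $Y_n$ are uniformly bounded, and
$\EE(Y_n\mid\cP_n)=0$. On an element of $\cP_{n+j}$ the pair $(\sigma_n,w_n)$
is constant and $u_n$ ranges over a set of diameter at most $2^{-j}\sqrt m$. So
$Y_n$ oscillates there by $O(2^{-j})$, and $\EE(Y_nY_{n+j})=O(2^{-j})$.
Therefore $\frac1N\sum_{n<N}Y_n$ has second moment $O(1/N)$. By the
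Borel--Cantelli lemma it tends to zero almost everywhere along the squares. As
the $Y_n$ are bounded, it does so along all the integers.
\end{proof}

\section{An unstable disk inside $\omega(x)$}\label{s.disk}

Given an embedded disk $\Delta$ and $x\in\Delta$, define $\chi_k^\Delta(x)$ in
the same way as $\chi_k(x)$, but requiring $E\subset T_x\Delta$ in
\eqref{e.time}. Theorem~\ref{t.A} is the case $\dim\Delta=d$ of the following
result.

\begin{theorem}\label{t.disk}
Let $f$ be a $C^r$ diffeomorphism, $1<r\le\infty$, and let $\Delta$ be a $C^r$
embedded disk of any dimension. For $\leb_\Delta$ almost every $x$ and every $k$
with $\chi^\Delta_k(x)>R(\omega(x))/r$, both conclusions of Theorem~\ref{t.A}
hold.
\end{theorem}

The case $r=\infty$ follows from the cases $r=2,3,\dots$, so let $r$ be finite,
and let $m=\dim\Delta$. For each $p\ge1$ take the $\delta$ associated with
$g=f^p$, and cover the interior of $\Delta$ by countably many embeddings
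$\sigma_0:Q\to\Delta$ with $\|\sigma_0\|_r\le\delta$. Perform the construction
of Section~\ref{s.times} for each $p$ and each $\sigma_0$. Discard
$\partial\Delta$ and the images of the countably many exceptional null sets.

Let $x$ be a remaining point with $\chi_k^\Delta(x)>R(\omega(x))/r$. Choose
$a>b>R(\omega(x))/r$, $A$ and $\theta>0$ such that the $(k,a,A)$-expanding times
of $x$, with subspaces in $T_x\Delta$, have upper density at least $2\theta$.
Put $c=(a-b)/2$. Since $C_2$ does not depend on $p$, we can fix $p$ so large
that
\begin{equation}\label{e.p}
1+\max_{\omega(x)}\|Df^p\|<e^{rpb}\qquad\text{and}\qquad\frac{C_2}{pc}<\theta .
\end{equation}
Write $g=f^p$ and $x=\sigma_0(t)$, and consider the sequences attached to $t$.

\begin{lemma}\label{l.rank}
There is $\kappa>0$ such that the $k$-th largest singular value of
$D\sigma_n(u_n)$ is at least $\kappa$ for a set of $n$ of upper density at
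least $\theta$.
\end{lemma}

\begin{proof}
The integers $n=\lfloor n'/p\rfloor$, with $n'$ an expanding time as above,
have upper density at least $2\theta$. By Lemma~\ref{l.loss} and \eqref{e.p},
those which also satisfy \eqref{e.loss} with $T=pc$ have upper density at least
$\theta$. Fix such an $n$. The constants $A_1,A_2,A_3$ below may depend on $x$,
$p$ and $\sigma_0$, but not on $n$.

Let $E\subset T_x\Delta$ be the subspace associated with $n'$. Let $v$ be any
vector in the $k$-dimensional preimage of $E$ under the isomorphism
$D(\sigma_0\circ\Psi_n)(u_n):\RR^m\to T_x\Delta$. Put
\[
v_n=v,\qquad v_{j-1}=D\tau_j(u_j)v_j,\qquad y_j=D\sigma_j(u_j)v_j .
\]
Then $y_0\in E$ and $y_j=Dg^j(x)y_0$. Since $0\le n'-pn<p$, \eqref{e.time}
gives
\[
|y_j|\le A_1e^{-pa(n-j)}|y_n|\quad\text{for }0\le j\le n .
\]
Let $\beta_j=e^{\xi_j}L(\sigma_{j-1})^{1/r}$. The set $\sigma_{j-1}(Q)$ contains
$g^{j-1}(x)$, which approaches $\omega(x)$. So \eqref{e.p} gives
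$L(\sigma_{j-1})^{1/r}\le e^{pb}$ for all large $j$. Together with
\eqref{e.loss}, this yields
\[
\beta_{j+1}\cdots\beta_n\le A_2e^{p(b+c)(n-j)}\quad\text{for }0\le j<n .
\]
Proposition~\ref{p.step}(2) says that
$|v_j|\le\beta_j(|v_{j-1}|+\delta^{-1}|y_j|)$. Also, $|v_0|$ is at most a
constant times $|y_0|$, because $\sigma_0$ is an embedding. Since $a-b-c=c$, we
obtain
\[
|v|\le\beta_1\cdots\beta_n|v_0|+\delta^{-1}\sum_{j=1}^n\beta_j\cdots\beta_n|y_j|
\le A_3\sum_{j=0}^ne^{-pc(n-j)}|y_n| .
\]
Hence $|D\sigma_n(u_n)v|=|y_n|\ge\kappa|v|$, with $\kappa=(1-e^{-pc})/A_3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.disk}]
Choose $N_i\to\infty$ which realizes the upper density in Lemma~\ref{l.rank}
and such that
\[
\frac1{N_i}\sum_{n<N_i}\delta_{(\sigma_n,w_n,u_n)}
\]
converges to a probability $\hat\nu$ on $\cX\times Q$. Let $\pi$ be its
marginal on $\cX$. By Lemma~\ref{l.equi},
\begin{equation}\label{e.hat}
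d\hat\nu(\sigma,w,u)=w(u)\,du\,d\pi(\sigma,w).
\end{equation}
The densities $w$ are bounded away from zero, so
$\supp\hat\nu=\supp\pi\times Q$. Let $\nu$ be the image of $\hat\nu$ under the
continuous map $(\sigma,w,u)\mapsto\sigma(u)$. Since $\sigma_n(u_n)=g^n(x)$, we
have $\nu=\lim\frac1{N_i}\sum_{n<N_i}\delta_{g^n(x)}$. Consequently
\begin{equation}\label{e.inside}
\sigma(Q)\subset\supp\nu\subset\omega(x)
\quad\text{for every }(\sigma,w)\in\supp\pi .
\end{equation}
Any such $\sigma$ is a limit of maps $\sigma_n$ with $n\to\infty$. So, by
Lemma~\ref{l.dist},
\begin{equation}\label{e.back}
g^{-j}\circ\sigma\ \text{ is $\delta2^{-j}$-Lipschitz for every }j\ge0 .
\end{equation}

The set where the $k$-th singular value of $D\sigma(u)$ is at least $\kappa$ is
closed, so its $\hat\nu$-measure is at least $\theta$. As $\cX\times\partial Q$
is null, this set contains a point $(\sigma_*,w_*,u_*)$ of $\supp\hat\nu$ with
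$u_*\in\inte Q$. After permuting the coordinates, $D\sigma_*(u_*)$ is injective
on $\RR^k\times\{0\}$. Hence there are a neighborhood $\mathcal U$ of
$(\sigma_*,w_*)$ in $\supp\pi$ and a cube
$S=S'\times S''\subset\RR^k\times\RR^{m-k}$ centered at $u_*$ such that $\sigma$
embeds every slice $S'\times\{u''\}$ whenever $(\sigma,w)\in\mathcal U$. By
\eqref{e.inside} and \eqref{e.back}, the images of these slices are
$k$-dimensional unstable disks in $\omega(x)$. This proves the first
conclusion.

The measure $\mu=\frac1p\sum_{i<p}f^i_*\nu$ is the limit of the empirical
measures of $x$ at the times $pN_i$. Let $\nu'$ be the image in $M$ of the
restriction of $\hat\nu$ to $\mathcal U\times S$. Then $0\ne\nu'\le p\mu$, and
$\nu'$ is $k$-smooth by \eqref{e.hat} and Fubini's theorem. The measure
\[
\nu''=\sum_{n\in\mathbb Z}2^{-|n|}f_*^n\nu'
\]
is $k$-smooth too. It is absolutely continuous with respect to $\mu$ and
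equivalent to $f_*\nu''$. So $Z=\{d\nu''/d\mu>0\}$ has positive $\mu$-measure
and is invariant up to a null set. The restriction of $\mu$ to $Z$ has a
density with respect to $\nu''$, and is therefore $k$-smooth.
\end{proof}

The disks obtained are of class $C^{q,\alpha}$. In particular they have the
regularity required in the definition of generalized $u$-Gibbs measures in
\cite{BB}.

\section{Dominated splittings beyond the Dini class}\label{s.dom}

In this section $f$ and $\Lambda$ are as in Theorem~\ref{t.C}, and
$k=\dim E^{cu}$.

\begin{theorem}\label{t.dom}
Let $\Delta$ be a $C^1$ embedded $k$-disk such that, for each
$x\in\Delta\cap\Lambda$, the space $T_x\Delta$ is the graph of a linear map
$E^{cu}_x\to E^{cs}_x$ of norm less than $1$. For $\leb_\Delta$ almost every
$x\in\Delta\cap\Lambda$ such that \eqref{nue} holds along $E^{cu}_x$, the set
$\omega(x)$ contains a $k$-dimensional unstable disk.
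\end{theorem}

Each point of $\Lambda$ has a neighborhood smoothly foliated by such disks, so
Theorem~\ref{t.C} follows by Fubini's theorem. The set of $x$ for which
$\omega(x)$ contains an unstable $k$-disk is indeed Lebesgue measurable: it is
the projection of a Borel subset of $M\times C^1([0,1]^k,M)$.

The density argument of \cite{AP1} needs bounded distortion, which \eqref{log}
does not provide. We use instead that the holes seen at different hyperbolic
times are almost disjoint. Non-summable variations of the same order occur in
Berbee's uniqueness criterion \cite{Be}.

Following \cite{ABV,AP1}, call $n$ a \emph{$c$-hyperbolic time} for
$x\in\Lambda$ if
\[
\prod_{i=j+1}^n\|Df^{-1}\mid E^{cu}_{f^i(x)}\|\le e^{-2c(n-j)}
\quad\text{for all }0\le j<n .
\]
On $T_\Lambda M$ we use the norm $|v|=\max\{\|v^{cs}\|,\|v^{cu}\|\}$, which is
uniformly equivalent to the Riemannian one. Given $x\in\Delta\cap\Lambda$, we
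write $z_j(y)=\exp_{f^j(x)}^{-1}(f^j(y))$ for those $y\in\Delta$ for which
$f^j(y)$ is close to $f^j(x)$. The constants $C$ may now depend on $f$,
$\Lambda$ and $c$.

\begin{lemma}\label{l.ball}
Given $c>0$, there is $\delta>0$ such that for each $\eta>0$ the following
holds for all large $n$. Let $x\in\Delta\cap\Lambda$ satisfy
$\dist(x,\partial\Delta)\ge\eta$ and have $n$ as a $c$-hyperbolic time. Then
there is a $C^1$ embedding $\Gamma$ of $\{u\in E^{cu}_{f^n(x)}:|u|\le\delta\}$
into the interior of $\Delta$, with $\Gamma(0)=x$, such that:
\begin{enumerate}
\item the $E^{cu}$-component of $z_n(\Gamma(u))$ is $u$, and $z_j\circ\Gamma$
is $e^{-c(n-j)}$-Lipschitz for $0\le j\le n$;
\item $|\det(Df^n\mid T_y\Delta)|\le C\sqrt n\,|\det(Df^n\mid T_{y'}\Delta)|$
for $y,y'$ in the image of $\Gamma$.
\end{enumerate}
Moreover, for fixed $0<s\le\delta$, any sequence of disks
$D_n(x,s)=f^n(\Gamma\{|u|\le s\})$ with $n\to\infty$ has a subsequence
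converging to a $k$-dimensional unstable disk.
\end{lemma}

\begin{proof}
Near the origin, the derivatives of the maps
$f_j=\exp^{-1}_{f^{j+1}(x)}\circ f\circ\exp_{f^j(x)}$ have a nondecreasing
modulus of continuity $\varpi(s)=o(1/|\log s|)$, independent of $x$ and $j$.
Consider the graph transform induced by $Df_j(z)$ on the linear maps
$L:E^{cu}\to E^{cs}$ with $\|L\|\le1$. For $z=0$ it is linear, of norm at most
$\lambda$. Fix $\lambda'\in(\lambda,1)$. If $\delta$ is small and
$|z|\le2\delta$, the transform preserves the condition $\|L\|\le1$ and is
$\lambda'$-Lipschitz, and
\begin{equation}\label{e.one}
|v|\le e^c\,\|Df^{-1}\mid E^{cu}_{f^{j+1}(x)}\|\,|Df_j(z)v|
\quad\text{for $v$ in the graph of }L .
\end{equation}

Let
\[
W=\{y\in\Delta:|z_j(y)|<2\delta e^{-c(n-j)}\text{ for }0\le j\le n\}.
\]
For $n$ large, $W$ is so close to $x$ that it stays away from $\partial\Delta$
and that, for $y\in W$, the image of $Dz_0(y)$ is the graph of a map $L_0(y)$
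of norm at most $1$. Then, for all $j\le n$, the image of $Dz_j(y)$ is the
graph of a map $L_j(y)$ of norm at most $1$, and
\begin{equation}\label{e.graph}
\|L_{j+1}(y)-L_{j+1}(y')\|\le\lambda'\|L_j(y)-L_j(y')\|
+C\varpi(|z_j(y)-z_j(y')|)
\end{equation}
for $j<n$. Let $F(y)$ be the $E^{cu}$-component of $z_n(y)$. By \eqref{e.one},
$F$ is a local diffeomorphism on $W$, and $Dz_j\circ DF^{-1}$ has norm at most
$e^{-c(n-j)}$. So the lift through $x$ of a segment starting at $0$, of length
less than $2\delta$, stays in a compact subset of $W$ and can be continued to
the end. These lifts define a $C^1$ right inverse $\Gamma$ of $F$ which
satisfies (1).

The logarithms of the Jacobians of $Df_j(z)$ on the graph of $L$ and of
$Df_j(z')$ on the graph of $L'$ differ by at most
$C(\varpi(|z-z'|)+\|L-L'\|)$. Sum over $j$, and use \eqref{e.graph} and (1).
The logarithm of the ratio of the Jacobians in (2) is then at most
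\[
C+C\sum_{i=0}^n\varpi(2\delta e^{-ci}).
\]
The $i$-th term is $o(1/i)$, so this is $o(\log n)$, and (2) follows.

Finally, \eqref{e.graph} and (1) give
\[
\|L_n(\Gamma(u))-L_n(\Gamma(u'))\|\le2(\lambda')^n+C\varpi(|u-u'|).
\]
By the Arzel\`a--Ascoli argument, a subsequence of the graphs $D_n(x,s)$
converges in the $C^1$ topology. By (1), the limit $\gamma$ satisfies
$\diam f^{-j}(\gamma)\le Ce^{-cj}$ for every $j\ge0$.
\end{proof}

Any point of $D_n(x,s)$ is joined to $f^n(x)$ inside this disk by a path of
length at most $Cs$. On the other hand, a path in $f^n(\Delta)$ starting at
$f^n(x)$ needs length at least $\delta/C$ to leave $D_n(x,\delta)$. So there is
$\delta'=\delta'(c)\in(0,\delta)$ such that
\begin{equation}\label{e.vitali}
D_n(x,\delta')\cap D_n(x',\delta')\ne\emptyset
\quad\Longrightarrow\quad f^n(x')\in D_n(x,\delta).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.dom}]
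Call $x\in\Lambda\cap(\Delta\setminus\partial\Delta)$ \emph{bad} if \eqref{nue}
holds along $E^{cu}_x$ and $\omega(x)$ contains no unstable $k$-disk. Let $x$ be
bad. By Lemma~\ref{l.pliss}, its $c$-hyperbolic times have positive upper
density for some rational $c>0$. By the last part of Lemma~\ref{l.ball}, there
is a rational $0<\eta\le\dist(x,\partial\Delta)$ such that, at all large
$c$-hyperbolic times, $D_n(x,\delta')$ has a point at distance more than $4\eta$
from $\omega(x)$. Take a finite subset $K$ of a fixed countable dense set, at
Hausdorff distance less than $\eta$ from $\omega(x)$. Then there is $n_0$ such
that, for all $n\ge n_0$, Lemma~\ref{l.ball} applies and:
\begin{itemize}
\item[(a)] $\dist(f^n(x),K)<\eta$;
\item[(b)] if $n$ is a $c$-hyperbolic time for $x$, then $D_n(x,\delta')$ has a
point at distance more than $3\eta$ from $K$.
\end{itemize}
There are countably many choices of $(c,\eta,K,n_0)$. It thus suffices to show
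that the set $H$ of bad points with given data is null. From now on $C$ may
depend on these data.

By Lemma~\ref{l.ball}(1), there is $l\ge1$ such that
$\dist(f^j(y),f^j(x))<\eta$ whenever $f^n(y)\in D_n(x,\delta)$ and
$0\le j\le n-l$. For $n\ge n_0$ let $G_n$ be the set of $y\in\Delta$ such that
\[
\dist(f^n(y),K)>2\eta\quad\text{and}\quad
\dist(f^j(y),K)<2\eta\ \text{ for }n_0\le j\le n-l .
\]
The sets $G_n$ and $G_{n'}$ are disjoint when $|n-n'|\ge l$. Hence
$\sum_n\leb_\Delta(G_n)<\infty$.

Let $H_n$ be the set of $x\in H$ having $n\ge n_0$ as a $c$-hyperbolic time.
For $x\in H_n$ the disk $D_n(x,\delta)$ is a $1$-Lipschitz graph over a ball,
so its volume is at most $C$. For the same reason, (b) shows that the points of
$D_n(x,\delta')$ at distance more than $2\eta$ from $K$ have volume at least
$1/C$. By (a), their preimages under $f^n$ lie in $G_n$. So
Lemma~\ref{l.ball}(2) gives
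\[
\leb_\Delta\big(f^{-n}D_n(x,\delta)\big)\le
C\sqrt n\,\leb_\Delta\big(G_n\cap f^{-n}D_n(x,\delta')\big).
\]
Choose a maximal family of points $x_i\in H_n$ with disjoint disks
$D_n(x_i,\delta')$; it is finite. By \eqref{e.vitali}, the set
$\widehat H_n=\bigcup_if^{-n}D_n(x_i,\delta)$ contains $H_n$. Summing over $i$,
we get $\leb_\Delta(\widehat H_n)\le C\sqrt n\,\leb_\Delta(G_n)$. Hence the
function
\[
\sum_{n\ge n_0}n^{-1/2}\,\mathbf 1_{\widehat H_n}
\]
is integrable on $\Delta$. But it is infinite on $H$, where the $c$-hyperbolic
times have positive upper density. Thus $\leb_\Delta(H)=0$.
\end{proof}

\section{Fat totally disconnected sets}\label{s.ex}

Here we prove Theorem~\ref{t.E}. We use the standard fact that an orientation
preserving embedding of two disjoint rectangles into the plane extends to a
diffeomorphism of the sphere $\RR^2\cup\{\infty\}$.

\begin{proof}[Proof of Theorem~\ref{t.E}(1)]
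Let $B=[-\frac32,\frac32]\times[-\frac34,\frac34]$ and
$S=[-\frac18,\frac18]\times[\frac78,\frac98]$. Take a smooth diffeomorphism
$f_0$ of the sphere such that
\[
f_0(x,y)=(x/8,2y)\ \text{ on }B,\qquad f_0(x,1+u)=(1-u,x)\ \text{ on }S .
\]
Let $n_0$ be large. For $n\ge n_0$, cut $I_n=[\frac1{n+1},\frac1n]$ into
$N_n=\lfloor2^{n/r}n^{-5}\rfloor$ equal pieces. The \emph{core} of a piece is
the concentric closed interval of relative length $1-n^{-2}$. Let $h_n$ be
affine on each piece, and let it map each core onto the interval of length
$(1+n^{-2})|I_{n+1}|$ concentric with $I_{n+1}$.

On each piece, let $\beta$ be $2^{-n}(1+h_n)$ times a bump function which equals
$1$ on the core and vanishes near the endpoints. Let $\beta=0$ elsewhere. We
can arrange that $|\beta^{(j)}|\le C_j2^{-n}(n^4N_n)^j$ on $I_n$ for every $j$.
The $C^r$ norm of $\beta$ on $I_n$ is then $O(2^{-n}(n^4N_n)^r)=O(n^{-r})$, so
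$\beta$ is $C^r$ and small. Let $\zeta$ be smooth, supported in
$(-\frac18,\frac18)$ and equal to $1$ near $0$. Define a $C^r$ diffeomorphism by
$f=f_0$ outside $S$ and
\[
f(x,1+u)=f_0\big(x+\zeta(x)\beta(u),\,1+u\big)\quad\text{on }S .
\]

Let $S_n=\{(x,1+u):0\le x\le8^{1-n},\ u\in I_n\}$. A point of $S_n$ with $u$ in
a core spends its next $n$ iterates in $B$, and
\[
f^{n+1}(x,1+u)=\big(8^{-n}(1-u),\,1+h_n(u)+2^nx\big).
\]
Say that a straight segment \emph{crosses} $S_n$ if it lies in $S_n$ and its
$u$-coordinate runs over all of $I_n$. On the part of such a segment over a
core, $f^{n+1}$ is affine. Since $2^nx=o(n^{-4})$, it stretches the
$u$-coordinate by at least $N_n/2$, and the image contains a segment crossing
$S_{n+1}$, of relative length $1-O(n^{-2})$.

Let $H$ be the compact set of points of $S_{n_0}$ which in this way visit
successively all the $S_n$, always over cores. It occupies a fraction at least
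$\prod_{n\ge n_0}(1-O(n^{-2}))>0$ of each vertical segment crossing $S_{n_0}$,
so it has positive area. Its points reach $S_n$ at time $n^2/2+O(n)$, and by
then the vertical vector has grown by at least $\prod_{n_0\le j<n}(N_j/2)$.
Hence $\overline\chi\ge(\log2)/r$ on $H$.

Take a totally disconnected compact set $H'\subset H$ of positive area. The
sets $f^i(H')$ accumulate only on the countable compact invariant set
\[
\mathcal O=\{(0,0)\}\cup\{(0,2^{-j}),\,(8^{-j},0):j\ge0\}.
\]
So $\Lambda=\mathcal O\cup\bigcup_{i\ge0}f^i(H')$ is compact and invariant. As a
countable union of zero-dimensional compact sets, it is zero-dimensional, hence
totally disconnected. An orbit segment of length $p$ in $\Lambda$ has only
$O(\sqrt p)$ points outside $B$, and $\|Df\|=2$ on $B$. Since the saddle $(0,0)$
belongs to $\Lambda$, we conclude that $R(\Lambda)=\log2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.E}(2)]
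Starting from $[0,1]$, remove from each of the $2^n$ intervals of generation
$n\ge0$ a central gap of length $\gamma_n=2^{-n}(n+10)^{-2}$. This leaves a
Cantor set $K$ of positive length. For $n\ge1$ put
$\varepsilon_n=\gamma_{n-1}/\gamma_n-2$, so that $0<\varepsilon_n=O(1/n)$. Fix a
smooth $\zeta\ge0$ with compact support in $(0,1)$ and integral $1$. Define
\[
\phi(x)=2+\varepsilon_n\,\zeta\big((x-x_0)/\gamma_n\big)
\]
on each gap $(x_0,x_0+\gamma_n)$ of generation $n\ge1$, and $\phi=2$ on the rest
of $\RR$.

Over a distance $s$, a bump of generation $n$ varies by at most
$C\varepsilon_n\min\{1,s/\gamma_n\}$. If $\gamma_n\ge\sqrt s$, this is
$O(\sqrt s)$. Otherwise $n\ge|\log s|/C$, and it is $O(1/|\log s|)$. The bumps
have disjoint supports, so $\phi$ has modulus of continuity $O(1/|\log s|)$.

The integral of $\phi$ over a gap, or over an interval, of generation $n\ge1$
is the length of a gap, or of an interval, of generation $n-1$. Let $J_0,J_1$
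be the intervals of generation $1$, and let $h_i$ be the primitive of $\phi$
which vanishes at the left end of $J_i$. Then $h_i'\ge2$, $h_i(J_i)=[0,1]$ and
$h_i(K\cap J_i)=K$. Take a $C^1$ diffeomorphism $f$ of the sphere with
\[
f(x,y)=\big(h_i(x),h_i^{-1}(y)\big)\quad\text{near }J_i\times[0,1],\quad i=0,1 .
\]
Use a smooth cutoff function to replace $f$, away from these two rectangles, by
a smooth $C^1$ approximation. Then $Df$ has modulus of continuity
$O(1/|\log s|)$ everywhere, and $K\times K$ is a hyperbolic horseshoe of
positive area.
\end{proof}

\end{document}
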